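\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm-intro}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{conventions}{Conventions}
\newtheorem*{orga}{Organization of the paper}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}\newcommand{\cR}{\mathcal R}
\newcommand{\PP}{\mathbb P}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}\newcommand{\DD}{\mathbb D}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Frac}{\operatorname{Frac}}\newcommand{\Sym}{\operatorname{Sym}}
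\newcommand{\reg}{\mathrm{reg}}

\title{On rational curves on smooth splinters in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Krah and Vial asked whether proper splinters in positive characteristic are separably rationally connected. We show that, for smooth projective splinters, this holds after a crepant purely inseparable cover. The cover may be singular, and we find a very free rational curve in its regular locus. In particular, smooth projective splinters are rationally connected. There is no assumption on the dimension, the characteristic, or the anticanonical divisor.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{splinter} is a Noetherian scheme whose structure sheaf is a direct summand of that of each finite cover. In positive characteristic, this condition restricts the global geometry of a proper variety. Bhatt \cite{Bha} proved that the higher cohomology of the structure sheaf vanishes. Krah and Vial \cite[Thms.~A--C]{KV} proved that the Nori fundamental group scheme is trivial, that the Kodaira dimension is negative and, in the smooth case, that there are no global $1$-forms. Separably rationally connected varieties have these three properties, and Krah and Vial ask whether proper splinters are separably rationally connected. Our aim is to construct the rational curves that this question predicts.

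\subsection*{Rational curves on smooth projective splinters}

\begin{thm-intro}
Let $X$ be a smooth projective variety of dimension $n>0$ over an algebraically closed field of positive characteristic. Assume that $X$ is a splinter.
\begin{enumerate}[label={\bf(\Alph*)}]
\item \emph{(Theorems \ref{thm:tower} and \ref{thm:main})} There is a finite purely inseparable morphism $\pi\colon Y\to X$, with $Y$ a splinter and $K_Y\sim\pi^*K_X$, such that $Y_\reg$ contains a very free rational curve. In particular, $Y$ is separably rationally connected.
\item \emph{(Corollary \ref{cor:main})} $X$ is rationally connected. More precisely, any finite number of general points lie on a rational curve that avoids a given closed subset of codimension at least $2$.
\item \emph{(Corollary \ref{cor:main})} $X$ is separably rationally connected if and only if $H^0(X,\Omega_X^i)=0$ for $2\le i\le n-1$.
\end{enumerate}
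\end{thm-intro}

The main statement is (A), and the other two follow from it. We do not treat singular or non-projective $X$, and we do not decide when the cover in (A) is nontrivial.

Rational \emph{chain} connectedness of threefolds in characteristic $p\ge 11$ was proved in \cite{GLP} in the globally $F$-regular case and in \cite{OPTWX} in the globally $+$-regular case. The closest work to ours is that of Jovinelly, Lehmann and Riedl \cite{JLR}. They show that a projective globally $F$-regular variety has a crepant purely inseparable cover with a very free curve, of possibly positive genus, in its smooth locus. They deduce rational chain connectedness, and they expect the cover to carry very free rational curves. Theorem (A) confirms this for covers of smooth varieties. Li and Liu \cite{LL} deduce from \cite{JLR} that projective splinters with semiample anticanonical divisor are rationally chain connected.

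\subsection*{The method}
We build the cover by successive foliation quotients, as in \cite{She,JLR}. The $F$-signature argument that stops this process in \cite{JLR} is not available for splinters. We use instead the algebraicity criterion of \cite{BM,Bos}, together with Bhatt's theorems.

The main difficulty is to reach genus zero. We work with \emph{bubbles}, that is, degenerating families of discs. A Frobenius splitting forces bubbles to exist along the generic arc of $X$. This rests on purity of $p$-rank strata \cite{dJO} and on a non-torsion argument in the spirit of \cite{PZ}. Clusters of such bubbles yield a disc in $Y_\reg$ with arbitrarily many deformations, with uniform estimates. We close this disc up to a projective line by a non-archimedean form of the substitution $z\mapsto H(z,z^N)$ of Poletsky \cite{Pol}. The gluing is modelled on the smoothing of combs \cite[II.7]{Kol}.

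\begin{orga}
Section \ref{S:cover} constructs the cover. Section \ref{S:bubbles} introduces bubbles, and Section \ref{S:generic} produces them along the generic arc. Section \ref{S:pos} makes them positive. Section \ref{S:glue} constructs the rational curve.
\end{orga}

\begin{conventions}
The field $k$ is algebraically closed of characteristic $p>0$, and $q$ denotes a power of $p$. The variety $X$ is a smooth projective splinter over $k$ of dimension $n\ge2$; the only such curve is $\PP^1$. Thus $X$ is $F$-split, $H^i(X,\cO_X)=0$ for $i>0$, and $\Pic X$ is free of finite rank \cite[\S3.1, \S9]{KV}. An open subset is \emph{big} if its complement has codimension at least $2$. We write $\eta$ for a generic point, $J_sX$ for the scheme of $s$-jets of arcs, and $K_\infty=\bigcup_s k(J_sX)$. Higher derivatives are Hasse derivatives. Norms are supremum norms.
\end{conventions}

\section{Crepant covers of splinters}\label{S:cover}

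\subsection{Slopes on $F$-split varieties}

\begin{proposition}[{\cite[\S\S2--3]{JLR}}]\label{prop:JLR}
Let $V$ be a normal projective $F$-split variety, and take slopes with respect to a nef curve class.
\begin{enumerate}
\item Semistable sheaves are strongly semistable. Consequently, semistability is preserved by reflexive tensor products and by purely inseparable pullback.
\item $\mu_{\min}(T_V)\ge0$.
\item The part $\cF\subseteq T_V$ of positive slopes is a $p$-closed foliation. If $V_1=V/\cF$, then $K_{V_1/V^{(1)}}$ is linearly equivalent to an effective divisor, and its pullback to $V$ is $(p-1)c_1(T_V/\cF)$.
\end{enumerate}
\end{proposition}

Fix an ample divisor $H$ on $X$. We polarize purely inseparable quotients of $X$ by ample divisors that pull back to multiples of $H$. Put $X_0=X$. Given a splinter $X_i$, let $\cF_i\subseteq T_{X_i}$ be the part of positive slopes, put $Q_i=T_{X_i}/\cF_i$, and let
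$\psi_i\colon X_i\to X_{i+1}=X_i/\cF_i$.
As $Q_i$ has degree zero, $K_{X_{i+1}/X_i^{(1)}}\sim0$ and $c_1(Q_i)$ is torsion. The splinter property lifts along finite covers of normal proper varieties with trivial relative canonical divisor \cite[Lem.~5.3(b)]{KV}. So $X_{i+1}$ is a splinter, and the construction continues.

\begin{lemma}\label{lem:restriction}
A torsion-free sheaf on $X_i$ with positive slopes is ample on a general complete intersection curve of suitable degrees.
\end{lemma}
\begin{proof}
The Harder--Narasimhan factors of its pullback to $X$ are strongly semistable of positive slope. Apply Langer's restriction inequality \cite[Thm.~3.1]{Lan} to their Frobenius pullbacks. On the generic member of $|mH|$, the normalized slopes of each factor then spread by $O(\sqrt m)$, whereas their mean grows linearly in $m$. By induction, the pullback is ample on a generic complete intersection curve of $X$. The image of that curve in $X_i$ is set-theoretically a complete intersection, and ampleness is an open condition.
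\end{proof}

\subsection{The tower stops}

\begin{theorem}\label{thm:tower}
We have $Q_i=0$ for some $i$.
\end{theorem}
\begin{proof}
Suppose not.

\emph{Step 1: formal leaves.} Let $U_i\subseteq X_i$ be a smooth big open subset on which $\cF_i$ is a subbundle. By \cite{Eke}, its image $U_{i+1}$ is smooth, and there is an exact sequence
\[0\to Q_i\xrightarrow{d\psi_i}\psi_i^*T_{U_{i+1}}\to F^*\cF_i\to0 .\]
The cokernel of $Q_i\to\psi_i^*Q_{i+1}$ has degree at most $0$ and is a quotient of $F^*\cF_i$. It therefore vanishes in codimension one. So the ranks of the $Q_i$ are non-increasing, and they equal some $r>0$ for $i\ge i_0$.

For such $i$, the map $\psi_i^*\cF_{i+1}\to F^*\cF_i$ of reflexive sheaves is an isomorphism in codimension one, hence on all of $U_i$. Thus $\cF_{i+1}$ is a subbundle on $U_{i+1}$, complementary to the image of $d\psi_i$. Write $U,\cF,Q$ for the objects of index $i_0$, and put $s=n-r$. The morphism $U\to U_{i_0+e}$ is finite flat of degree $p^{se}$, factors the $e$-th Frobenius, and has relative differentials $\cF^\vee$. Comparing ranks, we find that $U\times_{U_{i_0+e}}U$ is locally $\Spec\cO_U[\xi_1,\dots,\xi_s]/(\xi_j^{p^e})$. The union of these schemes is a formal subscheme $R\subseteq U\times U$. It is formally smooth over $U$, and the diagonal has conormal bundle $\cF^\vee$ in it.

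\emph{Step 2: algebraization.} Among the $n-1$ hypersurfaces of Lemma \ref{lem:restriction}, fix $s$ general ones and let the others vary in general pencils. We obtain a smooth projective family of curves $Z\to B$ with $\dim Z=r$, and a map $Z\to U$ generically transverse to $\cF$, such that $\cF$ is ample on the generic fibre $Z_b$. Let $\widehat W=Z\times_UR$, and let $\overline W\subseteq Z\times X_{i_0}$ be its Zariski closure. If $A$ is ample on $\overline W_b$, then
\[h^0(\overline W_b,A^m)\le\sum_{j\ge0}h^0(Z_b,A^m\otimes\Sym^j\cF^\vee)=O(m^{s+1}),\]
since only the terms with $j=O(m)$ contribute. Hence $\dim\overline W=n$, and $\widehat W$ is a formal branch of $\overline W$. Normalization separates formal branches. So an open subset $W$ of the normalization is smooth over $Z$, maps to $U$, and has a section along which its completion is $\widehat W$. By transversality, $W\to U$ is dominant, hence generically finite.

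\emph{Step 3: traces.} By a \emph{cover} we mean a smooth projective family of curves $Z'\to B'$, with $B'$ smooth, which is finite flat over $Z\to B$ after shrinking $B$. Put $W'=W\times_ZZ'$. Splinters are derived splinters \cite[Thm.~1.4]{Bha}. Applying this to a compactification of $W'$, we get a section of $\omega_{W'/U}$ whose associated functional $k(W')\to k(U)$ sends $1$ to $1$. Its trace in $\omega_{W/U}$ is therefore nonzero.

Filter $\omega_{W'/U}$ by the order of vanishing along $Z'$. The graded pieces are $\omega_{Z'}\otimes\cE_j$, where $\cE_j=\det Q\otimes\Sym^j\cF^\vee$, and traces respect the filtration. The bundle $\cE_0$ is torsion, and $\cE_j^\vee$ is ample on the fibres for $j>0$. So $H^1(Z'_b,\cE_j^\vee)$ is killed by a further cover: use \cite[Prop.~7.2]{Bha} if $j=0$, and Frobenius if $j>0$. By Serre duality, the trace from that cover is zero on sections of the $j$-th graded piece.

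By induction on $j$, every cover has a further cover from which all traces vanish to order at least $j$. But $H^0(Z_b,\omega_Z\otimes\cE_j)=0$ for all large $j$. So, for a suitable $Z'$, all traces from $W'$ to $W$ vanish. This is a contradiction.
\end{proof}

From now on, $Y=X_e$, where $e$ is the first index with $Q_e=0$, and $\psi\colon X\to Y$ is the quotient map. The morphism $Y\to X^{(e)}$ is finite, purely inseparable and crepant. Its $(-e)$-th Frobenius twist is the cover of Theorem (A).

\begin{corollary}\label{cor:RCC}
Any two geometric points of $X$ are joined by a chain of rational curves.
\end{corollary}
\begin{proof}
This is the usual bend-and-break argument; compare \cite{JLR}. It suffices to join two general points $y,y'$ of $Y$. By Lemma \ref{lem:restriction} and Frobenius pullback, there is a curve $f\colon C\to Y_\reg$ with $H^1(C,f^*T_Y(-c-c'))=0$ for all $c,c'$. Fix $c$. There is then a one-parameter family of maps sending $c$ to $y$ and a moving point $c'$ to $y'$. Let $c'$ tend to $c$ and resolve the indeterminacy. The exceptional tree joins $y$ to $y'$.
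\end{proof}

\section{Bubbles}\label{S:bubbles}

In this section $V\subseteq\PP^N$ is $X$ or $Y$, with homogeneous coordinates $z_0,\dots,z_N$.

\subsection{Definitions}

\begin{definition}
Let $\kappa\supseteq k$ be a field and put $A=\kappa[[\delta,t]]$. A point $g\in V(\Frac A)$ extends to the punctured spectrum of $A$, and its restriction to $\delta=0$ extends to an \emph{arc} $\gamma\in V(\kappa[[t]])$. We call $g$ a \emph{bubble} if $\gamma(0)$ is the generic point of $V$.

A bubble in $X$ is \emph{generic} if all jets of $\gamma$ are generic, so that $K_\infty\subseteq\kappa$, and if $\kappa$ is \emph{admissible}, that is, $K_\infty\kappa^q$ is separable over $K_\infty$ for some $q$.
\end{definition}

Admissibility is preserved by finitely generated extensions, by $\kappa\mapsto\kappa^{1/q}$, and by free composita over $K_\infty$. We also view $g$ as a map from the open unit disc over $\kappa((\delta))$.

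Write $g=[G_0:\dots:G_N]$ with the $G_i\in A$ coprime and $G_0$ a Weierstrass polynomial in $t$, of degree $h$. Then $G\equiv t^h\hat\gamma \bmod\delta$, where $\hat\gamma$ represents $\gamma$ and $\hat\gamma_0=1$. The pullback of an effective divisor $E\subseteq X$ is defined by a Weierstrass polynomial, whose degree we denote by $E\cdot g$. This defines a homomorphism $\Pic X\to\ZZ$, the \emph{class} of $g$.

The class is constant in families. Indeed, suppose $G$ has coefficients in a complete local domain $\cR$ and reduces to $t^h\hat\gamma$. For a form $f$ that vanishes on $E$ but not on $X$, the zero locus of $f(G)$ is finite over $\cR$. So the pullback of $E$ is finite flat over the open subset of $\Spec\cR$ where the $G_i$ have no common zero.

\subsection{Deforming bubbles}
A \emph{chart} is an open subset $V'=\{f\ne0\}\subseteq V_\reg$, with $z_0\mid f$, together with \'etale coordinates $x=(x_1,\dots,x_n)$ and a finite set of generators $\varphi$ of $\cO(V')$ that includes the $x_i$ and the $z_i/z_0$.

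\begin{lemma}\label{lem:hensel}
Given a chart and $m\ge1$, there is an integer $M$ with the following property. Let $g$ be a bubble, let $D_0$ be a Weierstrass polynomial divisible by $f(G)$, and put $D=D_0^M$. Then $D\varphi(g)\in A$ for each generator $\varphi$. Moreover, with $a=(a_1,\dots,a_n)$, there is $g_a\in V'(A[[a]][1/D])$ such that
\[x(g_a)=x(g)+Da,\qquad \varphi(g_a)-\varphi(g)\in D_0^m\,(a)\,A[[a]].\]
In particular, $g_a$ extends to $\Spec A[[a]][1/\delta]$ and agrees with $g$ to order $m$ along $D=0$.
\end{lemma}
\begin{proof}
By Eisenstein's theorem, $\partial^{[\alpha]}\varphi$ has a pole of order at most $c(|\alpha|+1)$ along $f=0$, where $c$ depends only on the chart. Define $g_a$ by Taylor's formula $\varphi(g_a)=\sum_\alpha(\partial^{[\alpha]}\varphi)(g)(Da)^\alpha$.
\end{proof}

We call such a $D$ a \emph{conductor} of $g$. One may substitute any topologically nilpotent functions for $a$.

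\begin{lemma}\label{lem:spray}
Let $R$ be a $\delta$-adically complete Noetherian domain. Let $G\in R^{N+1}$ define a morphism $g\colon\Spec R[1/\delta]\to V_\reg$, and let $\xi_1,\dots,\xi_n$ be sections of $g^*T_V$. For $M\gg0$, there is $G_\theta\in R[[\theta_1,\dots,\theta_n]]^{N+1}$, congruent to $G$ modulo $\delta(\theta)$, which defines a morphism $\Spec R[[\theta]][1/\delta]\to V_\reg$ with partial derivatives $\delta^M\xi_j$ at $\theta=0$.
\end{lemma}
\begin{proof}
Lift the $\xi_j$ to the affine cone over $V$. Then $G+\delta^M\sum\theta_j\xi_j$ satisfies the equations of the cone modulo $\delta^{2M-c}(\theta)^2$, for a fixed $c$. The ideals of the vertex and of the singular locus, evaluated at $G$, contain a fixed power of $\delta$. Now apply Elkik's form of Newton's lemma \cite[Lemme 1]{Elk}.
\end{proof}

A bubble \emph{lies in} an open subset $J^\circ\subseteq J_sV$ if its $s$-jet $J_sg$ with respect to $t$ maps the punctured spectrum into $J^\circ$.

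\begin{lemma}\label{lem:move}
Let $J^\circ\subseteq J_sX$ be a big open subset, and let $g$ be a bubble in $X$ whose arc has generic $s$-jet. Then there is a bubble lying in $J^\circ$ with the same field, arc and class. If $s=0$ and $g|_{t=0}\in J^\circ$, we can also keep $g|_{t=0}$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:spray} to a basis of $g^*T_X$, and substitute $\theta_j=\sum_{l\le s}\theta_{jl}t^l$. The resulting map to $J_sX$ is formally smooth along $\theta=0$, $\delta\ne0$. So the preimage of the complement of $J^\circ$ has codimension at least $2$ there. This preimage is finite over $\kappa[[\delta,\theta]][1/\delta]$, because the $s$-jet of the arc is generic. Its image is therefore a proper closed subset, and we choose $\theta_{jl}\in\delta\kappa[[\delta]]$ outside it. For the last assertion, substitute $t\theta_j$ for $\theta_j$.
\end{proof}

\subsection{Bubbles from chains}
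The next lemma makes essential use of the smoothness of $X$.

\begin{lemma}\label{lem:chain}
For every $x_0\in X(k)$, there is a bubble $g$ over a finite extension $\kappa$ of $k(X)$, with constant arc $\eta$ and with $g|_{t=0}=x_0$.
\end{lemma}
\begin{proof}
By Corollary \ref{cor:RCC}, a chain $E=E_1+\dots+E_m$ of projective lines joins $\eta$ to $x_0$ over some such $\kappa$. Realize $E$ as the exceptional divisor of the minimal resolution $S\to S_0$ of an affine toric surface, with all $E_i^2=-M$. Let $\partial$ be the sum of the two non-compact invariant curves. Extend $E\to X$ to $E+\partial$ by constant maps.

The obstruction to extending a map from $jE+\partial$ to $(j+1)E+\partial$ lies in $H^1(E,T_X\otimes\cO_E(-jE-\partial))$. For $M\gg0$, this group vanishes for all $j\ge1$. By Grothendieck's existence theorem, the resulting formal morphism is algebraic over the complete local ring of $S_0$ at its fixed point. Pull it back along a finite toric cover $\mathbb A^2\to S_0$.
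\end{proof}

\section{Bubbles along the generic arc}\label{S:generic}

The aim of this section is to prove the following.

\begin{theorem}\label{thm:generic}
For every prime divisor $E\subseteq X$, there is a generic bubble $g$ with $E\cdot g>0$.
\end{theorem}

\subsection{Logarithmic forms attached to a splitting}
Let $\sigma\in H^0(X,\omega_X^{1-p})$ be a Frobenius splitting, let $\Sigma$ be its divisor, and put $X^\circ=X\setminus\Sigma$. Let $\widetilde X\to X^\circ$ be the $\FF_p^\times$-torsor of $n$-forms $\omega$ with $\sigma\omega^{p-1}=1$. Locally it is given by $w^{p-1}=\sigma$, and $w^{-1}$ is an eigenfunction for the tautological character. We write $\chi$ for that character and for its Teichm\"uller lift.

Put $\nu_r=W_r\Omega^n_{\log}$. We use four standard facts.
\begin{enumerate}[label=(\alph*)]
\item For $V$ smooth of dimension $n$ over $k$, the group $H^0(V,\nu_r)$ is dual to $H^n_c(V,\ZZ/p^r)$ \cite{Gei}.
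\item On a regular $\FF_p$-scheme, a section of $\nu_r$ is determined by its generic value, and it extends across closed subsets of codimension at least $2$ \cite{Shi}.
\item The $p$-torsion subsheaf of $\nu_r$ is $\nu_1$ \cite{Shi}.
\item For a field $K$, one has $\nu_r(K)=K_n^M(K)/p^r$ \cite{BK}. So sections of $\nu_1$ have at most logarithmic poles, and the kernel of restriction to a finite extension is killed by the degree.
\end{enumerate}

\begin{lemma}\label{lem:witt}
For every $r$, the $\chi$-eigenspace of $H^0(\widetilde X,\nu_r)$ contains an element $\Omega_r$ of order $p^r$.
\end{lemma}
\begin{proof}
Let $\cL_r$ be the $\chi^{-1}$-eigenspace of the direct image of $\ZZ/p^r$ from $\widetilde X$, extended by zero to $X$. On the \'etale site there is an exact sequence
\[0\to\cL_1\to\omega_X\xrightarrow{\ \omega\,\mapsto\,\omega-\sigma\omega^p\ }\omega_X\to0 .\]
So $H^i(X,\cL_1)$ is the group of fixed points of $\sigma F$ on $H^i(X,\omega_X)$. It is $\FF_p$ for $i=n$, as $\sigma$ is a splitting. It is zero for $i>n$, and also for $i=n-1$, as $H^1(X,\cO_X)=0$. By d\'evissage, $H^n(X,\cL_r)\cong\ZZ/p^r$. We conclude by (a).
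\end{proof}

\subsection{The Hasse--Witt operator of a bubble}
Let $P$ be a monic polynomial of degree $(p-1)\ell$ over a field. Over the perfect closure, we define an operator on polynomials of degree at most $\ell-2$ by
\[\Phi_P(\phi)\,dt=C(P\phi\,dt),\]
where $C$ is the Cartier operator. It is nilpotent if and only if, for $e\gg0$, no polynomial $P^{(p^e-1)/(p-1)}\phi$ contains a monomial $t^j$ with $j\equiv-1\bmod p^e$. This is a closed condition on $P$. It is invariant under rescaling $t$, and it holds for $P=t^{(p-1)\ell}$.

For a bubble $g$ in $X$, we put $\ell=-K_X\cdot g$, and we let $P$ be the Weierstrass polynomial of $g^*\Sigma$.

\begin{lemma}\label{lem:hasse}
Let $g$ be a bubble in $X$ with $h>0$ and with $\kappa$ finitely generated over $k$. Let $\rho\in\delta\kappa[[\delta]]$ be a nonzero element such that $\rho^{-h}G(\rho u)$ has integral coefficients. Let $\bar G$ and $\bar P$ be the reductions of $\rho^{-h}G(\rho u)$ and $P_\rho=\rho^{-(p-1)\ell}P(\rho u)$.
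\begin{enumerate}
\item If $\Phi_{\bar P}$ is nilpotent, then $\bar G=(u-c)^h\hat\eta$ for some $c\in\bar\kappa$.
\item We have $\ell\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vector $\bar G$ is a polynomial of degree $h$ with leading coefficient $\hat\eta$. Hence, for any form $f$ not vanishing on $X$, all zeros of $f(G)$ satisfy $|t|\le|\rho|$. So $P_\rho$ is integral.

We argue by induction on $h$, and we freely replace $\kappa((\delta))$ by finite extensions. First, (1) implies (2), and this does not require $\rho$ to be given. Indeed, translate $t$ so that $G_0(0)=0$, and take $|\rho|$ as small as possible. Then $\bar G_0(0)=0$ and $\bar G\ne u^h\hat\eta$. So $\Phi_{\bar P}$ is not nilpotent, and it acts on a nonzero space.

We now prove (1). Let $R\colon\PP^1_\kappa\to X$ be the map defined by $\bar G$. It satisfies $R(\infty)=\eta$.

Suppose that $R$ is constant and that $\bar G_0$ has distinct roots $c_1,c_2,\dots$. Expanding at $c_i$ gives a bubble with smaller $h$, of anticanonical degree $\ell_i\ge2$. Then $\bar P=\Pi^{p-1}$ with $\Pi=\prod(u-c_i)^{\ell_i}$. The operator $\Phi_{\bar P}$ fixes $\Pi\cdot\big((u-c_1)^{-1}-(u-c_2)^{-1}\big)$, so it is not nilpotent.

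Suppose that $R$ is not constant. Away from finitely many closed points, the regular surface $\Spec\kappa[[\delta]]\langle u\rangle[1/P_\rho]$ maps to $X^\circ$. The pullback of $\widetilde X$ is $w^{p-1}=\varepsilon P_\rho$, where $\varepsilon$ is a unit of $\kappa[[\delta]]\langle u\rangle$. We may assume that $\varepsilon$ reduces to $1$. By (b), the pullback of $\Omega_r$ extends across the missing points. Restricting to $\delta=0$, we find that $R^*\Omega_r$ is regular on the curve $w^{p-1}=\bar P$ wherever $\bar P\ne0$. This includes points that $R$ maps into $\Sigma$. It is also regular above $\infty$.

Spread $R$, $\bar P$ and its roots out over a smooth variety $B_1$ with function field $\kappa$. The map $\PP^1\times B_1\to X$ is dominant and non-constant on the fibres. So $\PP^1\times B\to X$ is dominant and generically finite for a general linear section $B$ of dimension $n-1$. By (b), the regularity just proved holds over $B_1$, hence over $B$. By (d), the pullback of $\Omega_r$ to the cover of $\PP^1\times B$ is nonzero for $r\gg0$. By (c), some multiple of it is a nonzero section $\theta$ of $\nu_1$ in the $\chi$-eigenspace. Write
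\[\theta=w^{-1}\phi(u)\,du\wedge d\log b_1\wedge\dots\wedge d\log b_{n-1},\qquad \phi\in k(B)(u),\]
where the $b_i$ form a $p$-basis of $k(B)$. The function $\phi$ is regular where $\bar P\ne0$. At a root of $\bar P$, the pole of $\theta$ is logarithmic, so
$\operatorname{ord}\phi+1\ge\operatorname{ord}\bar P/(p-1)>0$.
Thus $\phi$ is a polynomial. Regularity above $\infty$ gives $\deg\phi\le\ell-2$. Finally, $C^e\theta=\theta$ and $w^{-1}=w^{-p^e}\bar P^{(p^e-1)/(p-1)}$. So $\bar P^{(p^e-1)/(p-1)}\phi$ contains a monomial of exponent $-1$ modulo $p^e$, for every $e$. Hence $\Phi_{\bar P}$ is not nilpotent over $k(B)$, nor therefore over $\kappa$.
\end{proof}

The next lemma is the $p$-rank case of purity \cite{dJO}. We include its short proof.

\begin{lemma}\label{lem:purity}
Let $\cR$ be a complete Noetherian local domain of characteristic $p$. Let $P\in\cR[t]$ be monic of degree $(p-1)\ell$, with $\Phi_P$ nilpotent at the closed point. Then $\Phi_P$ is nilpotent on a closed subset of codimension at most $\ell-1$.
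\end{lemma}
\begin{proof}
The transpose of $\Phi_P$ has the form $v\mapsto Mv^{(p)}$, where $M$ is a matrix of size $\ell-1$ over $\cR$. Its fixed vectors form an \'etale $\cR$-scheme. After a finite extension, $\cR$ is normal and all generic fixed vectors are rational. Suppose there is a nonzero one. It cannot be integral, since it would specialize to a nonzero fixed vector at the closed point. So it has a pole along a prime of height one, and the number of fixed vectors drops there. Pass to the quotient by that prime and repeat. This happens at most $\ell-1$ times.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}
Let $g$ be given by Lemma \ref{lem:chain}, with $x_0\in E$. Choose a chart disjoint from $E$, with $x_i=z_i/z_0$. For $1\le i\le n$, write $G_i=G_0r_i+b_i$ with $\deg b_i<h$. Thus $r_i$ is the part of $x_i(g)\in\kappa((t))[[\delta]]$ with non-negative powers of $t$. Fix a large integer $s$.

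\emph{Step 1: a deformation ring.} Over complete local $\kappa[[\delta]]$-algebras, consider the solutions $G$ of the equations of $X$ such that: $G$ reduces to $t^h\hat\eta$; $G_0$ is a Weierstrass polynomial; and each $r_i$ differs from that of $g$ by a polynomial of degree less than $s$. A first-order deformation is determined by $G_0,\dots,G_n$. So this functor is represented by a complete Noetherian local ring $\cR$.

We compute the local ring of $\cR[1/\delta]$ at $g$. Its points with values in a finite local $\kappa((\delta))$-algebra are the deformations of $g\colon\Spec A[1/\delta]\to X$ that satisfy the condition on the $r_i$. Indeed, the coefficients of such a deformation generate a finite local $\kappa[[\delta]]$-algebra. Without the condition, deformations are unobstructed.

Let $M$ be the free $A$-module of sections of $g^*T_X$ on the punctured spectrum. The linearization of the condition is the map $M\to t^sA^n$ that takes the terms of order at least $s$ in $dx(\xi)$. Now $M/\delta M\subseteq\kappa((t))^n$ is a lattice of index $\ell$ relative to $\kappa[[t]]^n$. It contains $t^s\kappa[[t]]^n$ when $s$ is large. So the map is surjective, with kernel of rank $\ell+ns$. Hence $\cR[1/\delta]$ is regular of dimension $\ell+ns$ at $g$.

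Let $\cR'$ be the normalization of the component through $g$. It has dimension $\ell+ns+1$. At its generic point, the $G_i$ have no common zero, and the pullback of $\Sigma$ is defined by a monic polynomial $P$ of degree $(p-1)\ell$. Since $P$ divides a Weierstrass polynomial over $\cR'$, it is itself a Weierstrass polynomial over $\cR'$. By Lemma \ref{lem:purity}, there is a prime $\mathfrak p$ containing $\delta$ and $G_0(0)$, at which $\Phi_P$ is nilpotent, with
\[\dim\cR'/\mathfrak p\ge(\ell+ns+1)-(\ell-1)-2=ns .\]

\emph{Step 2: the coefficients $G_{ij}$ of $t^j$ in $G_i$ lie in $\mathfrak p$ for $j<h$.} Suppose not. Adjoin the roots $G_{ij}^{1/(h-j)}$, and take the normalized blow-up of the ideal that they generate. Choose a closed point $z$ of the strict transform of $V(\mathfrak p)$, and a generator $\rho$ of the exceptional ideal at $z$. Then $\rho^{-h}G(\rho u)$ and $P_\rho$ are regular at $z$. Their values at $z$ satisfy $\bar G_0(0)=0$ and $\bar G\ne u^h\hat\eta$, and $\Phi_{\bar P}$ is nilpotent. The completion of a divisorial valuation ring centred at $z$ now gives a bubble that contradicts Lemma \ref{lem:hasse}.

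\emph{Step 3: conclusion.} The ring $\cR/(\delta,G_{ij}:j<h)$ parametrizes the arcs near $\eta$ whose coordinates are polynomials of degree less than $s$. It is a power series ring over $\kappa$ in $ns$ variables. As $\cR'/\mathfrak p$ is finite over it and has dimension at least $ns$, it injects into $\cR'/\mathfrak p$.

A divisorial valuation centred at $\mathfrak p$ therefore gives a bubble $g'$, of the same class as $g$, whose arc has generic $(s-1)$-jet. Its field is finitely generated over a separable extension of $k(J_{s-1}X)$. By Lemma \ref{lem:hensel}, $g'$ has a conductor whose degree $d$ depends only on $h$ and the chart. We may assume $s>d$. Substitute $a_i=\sum_{j\ge s-d}a_{ij}t^j$ in $g'_a$, where the $a_{ij}$ are new indeterminates. The result is a generic bubble. It still meets $E$, since it agrees with $g'$ along the conductor. \qed

\section{Positivity of generic bubbles}\label{S:pos}

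\subsection{Lattices and clusters}
Let $\cV$ be a vector bundle of rank $r$ on a big open subset $J^\circ\subseteq J_sX$. We allow ourselves to pull back to larger $s$. Since $\Pic J^\circ=\Pic X$, we may regard $\det\cV$ as a line bundle on $X$.

Let $g$ be a generic bubble lying in $J^\circ$. Let $M(g)$ be the free $A$-module of sections of $(J_sg)^*\cV$ on the punctured spectrum, and put $\Lambda(g)=M(g)/\delta M(g)$. A frame of $\cV$ on a dense open subset $J'$ identifies $\Lambda(g)$ with a lattice in $\kappa((t))^r$. We write
\[\Lambda(g)=\bigoplus_l t^{-e_l(g)}\kappa[[t]]\,w_l,\qquad e_1(g)\ge\dots\ge e_r(g),\]
where $(w_l)$ is a basis of $\kappa[[t]]^r$. The $e_l(g)$ do not depend on the frame, and their sum is $\det\cV\cdot g$.

Take $J'$ to be a principal open subset over a chart. In Lemma \ref{lem:hensel}, choose $D_0$ such that $J_sg\in J'(A[1/D_0])$, and choose $m$ large. Treat the derivatives of $a$ of order at most $s$ as further formal variables. Then $J_sg_a$ maps into $J'$ away from $D=0$, and it agrees with $J_sg$ to high order along $D=0$. It follows that
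\begin{equation}\label{eq:same}
\text{in the given frame, the sections of $\cV$ along $g$ and along $g_a$ are the same.}
\end{equation}
We also arrange that $DA^r\subseteq M(g)\subseteq D^{-1}A^r$, and that the divisors outside the chart generate $\Pic X$.

\begin{proposition}\label{prop:cluster}
Fix finitely many generic bubbles over a common field $\kappa$, lying in $J^\circ$, with conductors as above. There is an integer $N_0$ with the following property. Let $g_1,\dots,g_b$ be any list of these bubbles, with repetitions allowed. Let $u_i\in k$ be distinct, and let $N_i\ge N_0$. Then there are a finite extension $\cO$ of $\kappa^{1/q}[[\rho]]$, homomorphisms
\[\tau_i\colon A\to\cO[[t]],\qquad\delta\mapsto\rho^{N_i},\quad t\mapsto t-c_i,\quad c_i=\rho u_i,\]
which map $\kappa$ into $\cO$ and lift its inclusion in the residue field, and a generic bubble $g'$ over $\cO$, such that:
\begin{enumerate}
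\item on $\DD_i=\{|t-c_i|\le|\rho|^2\}$, the bubble $g'$ is obtained from $(g_i)_a$ by applying $\tau_i$ and substituting for $a$ a function whose derivatives of order at most $s$ have norm less than $1$;
\item outside the open discs $|t-c_i|<|\rho|^2$, the jet $J_sg'$ reduces to the $s$-jet of $\gamma$;
\item if $u_1=0$, then $\tau_1|_\kappa$ tends uniformly to the inclusion as $\min N_i\to\infty$.
\end{enumerate}
\end{proposition}

We call $g'$ a \emph{cluster} of the $g_i$. It lies in $J^\circ$, and its class is the sum of their classes. It is essential that $N_0$ does not depend on $b$.

\begin{proof}
Write $x(\gamma)=\sum\gamma_jt^j$. Let $d_i$ be the degree of the conductor of $g_i$, and let $d$ bound the $d_i$. Separable extensions are formally smooth. So, by admissibility, there is a homomorphism $\kappa\to\kappa^{1/q}[[y_i]]$ that lifts the inclusion, sends $\gamma_j$ to $\gamma_j+y_{ij}^q$ for $j<d_i$, and fixes the other $\gamma_j$. Here each $y_{ij}$ is a vector of $n$ variables. This defines $\tau_i$, with $y$ still to be chosen.

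Let $D_i$ be the image of the conductor under $\tau_i$. Write $\tau_i(x(g_i))=r_i+b_i/D_i$ with $\deg b_i<d_i$. Modulo $\rho^{N_i}$, we have
\[b_i\equiv0,\qquad D_i\equiv(t-c_i)^{d_i},\qquad r_i\equiv x(\gamma)(t-c_i)+\sum_{j<d_i}y_{ij}^q(t-c_i)^j .\]
Put $\xi=x(\gamma)+\sum_ib_i/D_i$, and impose the conditions
\[x(\gamma)-r_i+\sum_{j\ne i}b_j/D_j\equiv0\pmod{D_i}.\]
For $N_0$ large, the inverse of $D_j$ modulo $D_i$ has denominator at most $\rho^{2d}$. So the conditions read $y^q=\Psi(y)$, where $\Psi$ has entries in $\rho\,\kappa^{1/q}[[\rho,y]]$. They define a finite flat local algebra over $\kappa^{1/q}[[\rho]]$. Hence they have a solution in the maximal ideal of a finite extension $\cO$. If $c_1=0$, then $y_1^q=O(\rho^{\min N_i-2d})$, which proves (3).

On $\DD_i$ we now have $\xi=\tau_i(x(g_i))+D_ia_i$. The function $a_i$ is the sum of an element of $\mathfrak m_{\cO}[[t]]^n$ and of a function of norm at most $|\rho|^{N_0-3d}$. So it satisfies the bounds in (1) once $N_0>3d+2s$, and Lemma \ref{lem:hensel} lifts $\xi$ to $X$ over $\DD_i$.

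Outside the open discs, $\xi-x(\gamma)$ and its derivatives of order at most $s$ have norm less than $1$. There, $\xi$ lifts uniquely to the residue class of $\eta$. On the boundary circles, both lifts lie in that residue class, so they agree. For each generator $\varphi$, the function $\varphi\prod D_i$ is then analytic and bounded on the open unit disc. So the glued map is a point of $X(\Frac\cO[[t]])$, with arc $\gamma$.
\end{proof}

\subsection{A Cousin problem with uniform bounds}
Let $L$ be a complete algebraically closed non-archimedean field. Consider finitely many discs $\DD_i=\{|z_i|\le\varrho_i\}$, with $\varrho_i<1$, in distinct residue classes of $\PP^1_L$. Here $z_i=u-u_i$ or $z_i=1/u$. Let $C_i$ be the boundary circles, and let $\Omega$ be the complement of the open discs.

\begin{lemma}\label{lem:cousin}
Let $\Delta_i=\operatorname{diag}(d_{i1},\dots,d_{ir})$, where each $d_{il}$ or its inverse is a monic polynomial in $z_i$ with roots in the open disc. Let $\vartheta<1$. Assume that $\vartheta\le\|d_{il}\|_{C_i}\le\vartheta^{-1}$ and that $\sum_i\deg d_{il}\le1$ for every $l$. Let $B_i$ be matrices on $C_i$ with $\|B_i-\Delta_i\|<\vartheta^3$. Then the map
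\[\cO(\Omega)^r\oplus\bigoplus_i\cO(\DD_i)^r\to\bigoplus_i\cO(C_i)^r,\qquad(v,(\theta_i))\mapsto(v-B_i\theta_i)_i,\]
has a linear right inverse of norm at most $\vartheta^{-3}$.
\end{lemma}
\begin{proof}
By a Neumann series, we may assume $B_i=\Delta_i$ and $r=1$. Let $(\phi_i)$ have norm at most $1$. After subtracting the sum of the polar parts, each $\phi_i$ is holomorphic on $\DD_i$. If $\deg d_i>0$, the remainder of $\phi_i$ modulo $d_i$ has coefficients of absolute value at most $\vartheta^{-1}$.

Let $\mathfrak Z$ and $\mathfrak P$ be the total divisors of zeros and poles of the $d_i$ inside the discs. They are disjoint on $\PP^1_{\cO_L}$, and $\deg(\mathfrak P-\mathfrak Z)\ge-1$. So $H^0(\cO(\mathfrak P))\to\cO_{\mathfrak Z}$ is surjective over $\cO_L$. We obtain $v$ with the prescribed remainders and with Gauss norm at most $\vartheta^{-1}$. Then $\|v\|_\Omega\le\vartheta^{-2}$, and $\theta_i=(v-\phi_i)/d_i$ has norm at most $\vartheta^{-3}$.
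\end{proof}

We apply this to clusters in the coordinate $u=t/\rho$, over a completed algebraic closure of $\Frac\cO$. For a cluster, let $\cL$ be the module of $v\in\cO[[t]][1/\prod(t-c_i)]^r$ whose Laurent expansion at each $c_i$ lies in the lattice spanned by $\tau_i\Lambda(g_i)$. It is reflexive, hence free over $\cO[[t]]$. Its reduction $\bar\cL$ is a lattice whose exponents have sum $\sum_{i,l}e_l(g_i)$.

\begin{lemma}\label{lem:small}
For a fixed list and all $N_i\gg0$, we have $\bar\cL\subseteq\Lambda(g')$. In particular, $e_r(g')\ge\sum_ie_r(g_i)$.
\end{lemma}
\begin{proof}
Let $B_i$ be a basis matrix of $M(g_i)$, and let $\bar B_i$ be its reduction. For $v\in\cL$, the vector $v_i=\tau_i(B_i\bar B_i^{-1})v$ is a section along $g'$ on $\DD_i$, by \eqref{eq:same}. Moreover $\|v_i-v\|_{C_i}\le|\rho|^{N_i-c}$, where $c$ is independent of the $N_i$. Apply Lemma \ref{lem:cousin} with the scalar matrices $\rho^{-d_i}D_i$ on $\DD_i$, allowing a pole of order $\sum d_i$ at $\infty$. We obtain a correction of $v$ that is congruent to $v_i$ modulo $D_i$ for every $i$. It is a section along $g'$, and it has the same reduction as $v$.
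\end{proof}

\begin{lemma}\label{lem:mix}
Let $\cF\subseteq\cV$ be a saturated subsheaf, with quotient $Q$. Let $g_1,g_2$ be generic bubbles lying in $J^\circ$, and assume that $g_1$ lies in the locus where $\cF$ is a subbundle. Assume that:
\begin{enumerate}
\item the exponents of $g_1$ for $\cF$ are at least $f_1$, and those for $Q$ are at least $a_1$;
\item $\Lambda(g_2)\supseteq t^{-f_2}\gamma^*\cF+t^{-a_2}\gamma^*\cV$.
\end{enumerate}
Then there is a constant $c$ such that, for all $b_1,b_2\ge1$, some cluster $g'$ of $b_1$ copies of $g_1$ and $b_2$ copies of $g_2$ satisfies
\[e_r(g')\ge\min(b_1f_1+b_2f_2,\ b_1a_1+b_2a_2)-c .\]
\end{lemma}
\begin{proof}
Use a frame adapted to $\cF$. Along $g_2$, there is a matrix of sections that reduces to $\operatorname{diag}(t^{-f_2},t^{-a_2})$. Along $g_1$, there is a block upper triangular matrix of sections whose diagonal blocks reduce to $t^{-f_1}$ and $t^{-a_1}$. Its upper right block may have a pole in $\delta$.

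Conjugation by $S=\operatorname{diag}(\rho^{N'},1)$ multiplies upper right blocks by $\rho^{N'}$ and lower left blocks by $\rho^{-N'}$. Give the copies of $g_1$ the exponent $N_1$, and those of $g_2$ the exponent $N_2$, where $0\ll N_1\ll N'\ll N_2$. Apply $\tau_i$, conjugate by $S$, and rescale the columns. On $C_i$, the matrices are then as close as we wish to diagonal matrices of powers of $u-u_i$. So Lemma \ref{lem:cousin} applies. The numbers $\vartheta,N_1,N',N_2$ do not depend on $b_1,b_2$.

Choose $c$ with $|\rho|^{c-N'}\vartheta^{-4}<1$, and let $e$ be the right-hand side of the asserted inequality. At $\infty$, put $z=1/u$ and use the scalar matrix $z^{e+c}$, on a disc of radius $\varrho$ with $\varrho^{|e|+c}\ge\vartheta$. For a standard basis vector $w$, solve the Cousin problem with datum $z^eSw$ at $\infty$ and $0$ elsewhere. The solution satisfies $v=z^e(Sw+z^c\theta)$ near $\infty$, with $\|\theta\|\le\vartheta^{-4}$. By \eqref{eq:same}, $\rho^{-e}S^{-1}v$ is a section along $g'$. Since $z=\rho/t$, it reduces to $t^{-e}w$.
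\end{proof}

\subsection{Positive bundles have positive bubbles}
Choose finitely many generic bubbles whose classes span the same space as those of all generic bubbles. Let $\beta$ be the sum of their classes. It is the class of a cluster. If a prime divisor $E$ had $E\cdot\beta=0$, it would have degree zero on every generic bubble. So Theorem \ref{thm:generic} gives
\begin{equation}\label{eq:beta}
E\cdot\beta>0\quad\text{for every nonzero effective divisor }E\subseteq X .
\end{equation}
We call $\cV$ \emph{positive} if, at every jet level, each nonzero torsion-free quotient of each Frobenius pullback of $\cV$ has positive degree on $\beta$. Frobenius pullbacks and quotients of positive bundles are positive.

\begin{theorem}\label{thm:positive}
If $\cV$ is positive, then there is a generic bubble $g$ lying in $J^\circ$, whose class is a positive multiple of $\beta$, with $e_r(g)\ge1$.
\end{theorem}
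\begin{proof}
We argue by induction on $r$. Consider generic bubbles $g$ lying in $J^\circ$, of class $m(g)\beta$ with $m(g)\ge1$. They exist by Lemma \ref{lem:move}. Put $\mu=\sup e_r(g)/m(g)$, and suppose that $\mu\le0$.

Call a sequence of such bubbles \emph{optimal} if $m\to\infty$, all the ratios $e_l/m$ converge, and $e_r/m\to\mu$. Optimal sequences exist by Lemma \ref{lem:small}. Choose one, $(g_\nu)$, for which the number $j$ of limits greater than $\mu$ is maximal. Since $\det\cV\cdot\beta>0$, we have $1\le j<r$. This already settles $r=1$. Put
\[\Gamma_\nu=e_j(g_\nu)-e_{j+1}(g_\nu),\qquad\pi_\nu=w_1\wedge\dots\wedge w_j .\]
The ratio $\Gamma_\nu/m(g_\nu)$ has a positive limit. Below, $\Pi\wedge\pi$ denotes the vector of $2\times2$ minors of two elements of $\bigwedge^j$.

\emph{Step 1: an estimate.} Consider a sequence of clusters $g'$ as in Lemma \ref{lem:small}, made of bubbles $g_\nu$ with $\nu\to\infty$, and put $m=m(g')$. Then $e_r(g')/m\to\mu$. By maximality of $j$, also $e_l(g')/m\to\mu$ for every $l>j$. The same therefore holds for the exponents $\bar e_l$ of $\bar\cL$.

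Lift an adapted basis of $\bar\cL$ to a basis $v_1,\dots,v_r$ of $\cL$, and put
\[\Pi=\prod_i(t-c_i)^{e_1(g_i)+\dots+e_j(g_i)}\;v_1\wedge\dots\wedge v_j .\]
This vector has entries in $\cO[[t]]$. Its reduction vanishes at $t=0$ to order
\[\lambda=\sum_{l>j}\Big(\bar e_l-\sum_ie_l(g_i)\Big)=o(m).\]
By the definition of $\cL$,
\begin{equation}\label{eq:div}
(t-c_i)^{\Gamma_i}\ \text{ divides }\ \Pi\wedge\tau_i\pi_i .
\end{equation}
Let $\|\cdot\|$ be the norm on $|t|\le|\rho|$. Then $\|\Pi\|\ge|\rho|^\lambda$. Once normalized to norm $1$, the vector $\Pi(\rho u)$ reduces to a nonzero polynomial vector $\bar\Pi(u)$ of degree at most $\lambda$.

\emph{Step 2: a canonical subsheaf.} Take $m(g_{\nu'})$ copies of $g_\nu$ and $m(g_\nu)$ copies of $g_{\nu'}$, over any free compositum of their fields over $K_\infty$. By \eqref{eq:div}, the polynomial $\bar\Pi\wedge\pi_\nu(0)$ has at least $m(g_{\nu'})\Gamma_\nu$ zeros. For $\nu,\nu'$ large, this exceeds $\lambda$. So $\bar\Pi$ is proportional to $\pi_\nu(0)$, and likewise to $\pi_{\nu'}(0)$.

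Thus the point $[\pi_\nu(0)]$ of the Grassmannian is independent of large $\nu$. Taking $\nu=\nu'$ and varying the compositum, we see that it is defined over the perfect closure of $K_\infty$. Replacing $\cV$ by a Frobenius pullback multiplies all exponents by the same power of $p$. So we may assume that this point is defined over $K_\infty$. It then defines a saturated subsheaf $\cF\subseteq\cV$ of rank $j$, at some jet level. Choose a frame adapted to $\cF$, and normalize $\pi_\nu(0)$ to be the first coordinate vector $\epsilon$.

\emph{Step 3: high contact with $\cF$.} Take two copies of $g_\nu$, with $c_1=0$ and $c_2=\rho$. By \eqref{eq:div}, $\|\Pi\wedge\tau_i\pi_\nu\|\le|\rho|^{\Gamma_\nu}$ for $i=1,2$. The ultrametric inequality for the projective distance gives
\[\|\tau_1\pi_\nu\wedge\tau_2\pi_\nu\|\le|\rho|^{\Gamma_\nu-\lambda}.\]
Evaluate at $t=\rho$, where $\tau_2\pi_\nu$ equals $\epsilon$. By Proposition \ref{prop:cluster}(3), with the $N_i$ large, we get $\pi_\nu(t)\wedge\epsilon\equiv0\bmod t^{\Gamma_\nu-\lambda}$. Hence the span of $w_1,\dots,w_j$ agrees with $\gamma^*\cF$ to that order. Put $a_\nu=e_r(g_\nu)$ and $f_\nu=a_\nu+\Gamma_\nu-\lambda$. Then
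\[\Lambda(g_\nu)\supseteq t^{-f_\nu}\gamma^*\cF+t^{-a_\nu}\gamma^*\cV,\qquad\frac{a_\nu}{m(g_\nu)}\to\mu,\qquad\frac{f_\nu}{m(g_\nu)}\to\mu'>\mu .\]

\emph{Step 4: mixing.} Restrict $Q=\cV/\cF$ to the big open subset where $\cF$ is a subbundle. By induction, there is a generic bubble $g_0$ lying there, of class $m_0\beta$, whose exponents for $Q$ are at least $1$. Let $f_0$ be its least exponent for $\cF$.

Apply Lemma \ref{lem:mix} to $g_0$ and $g_\nu$, where the copies of $g_0$ make up a fixed rational proportion $\alpha>0$ of the class. Let the number of copies tend to infinity, and then let $\nu\to\infty$. We obtain
\[\mu\ge\min\big(\alpha f_0/m_0+(1-\alpha)\mu',\ \ \alpha/m_0+(1-\alpha)\mu\big).\]
For small $\alpha$, both terms exceed $\mu$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:positive}
Let $U=\psi^{-1}(Y_\reg)$ and $\cV=\psi^*T_Y|_U$. There is a generic bubble $g$ lying in $U$ with $\Lambda(g)\supseteq t^{-1}\gamma^*\cV$.
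\end{corollary}
\begin{proof}
We check that $\cV$ is positive. The variety $Y$ is $\mathbb Q$-factorial, and $\beta$ defines nef curve classes on $X$ and on $Y$. We take slopes with respect to them.

Suppose $\mu_{\min}(T_Y)=0$. By Proposition \ref{prop:JLR}(3) and \eqref{eq:beta}, $T_Y$ then has a nonzero torsion-free quotient with torsion first Chern class. This contradicts the choice of $Y$. Hence $\mu_{\max}(\cV^\vee)<0$. Also $\mu_{\max}(\Omega_X)\le0$.

Let $Q$ be a torsion-free quotient, of rank $a>0$, of the pullback of $F^{e*}\cV$ to $J_sU$. The direct image of $\cO_{J_sU}$ is filtered by tensor products of symmetric powers of $\Omega_U$. So there is a nonzero map
\[(\det Q)^{-1}\to\textstyle\bigwedge^aF^{e*}\cV^\vee\otimes\Sym^{a_1}\Omega_U\otimes\dots\otimes\Sym^{a_s}\Omega_U .\]
By Proposition \ref{prop:JLR}(1), the target has negative slopes. Thus $\det Q\cdot\beta>0$.
\end{proof}

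\section{Very free rational curves}\label{S:glue}

\begin{theorem}[Theorem (A)]\label{thm:main}
There is a morphism $f\colon\PP^1_k\to Y_\reg$ with $f^*T_Y$ ample.
\end{theorem}
\begin{proof}
Let $g$ be the bubble of Corollary \ref{cor:positive}, with field $\kappa$. Let $L$ be a completed algebraic closure of $\kappa((\rho))$. By spreading out, it suffices to find the curve over $L$. Fix a chart $(Y',x)$ of $Y$. Let $\mathbb B\subseteq Y(L)$ be the residue class of $\psi(\gamma(0))$. The coordinates $x$ identify it with an open polydisc.

By Lemmas \ref{lem:chain} and \ref{lem:move}, followed by $\psi$, there is a bubble $g_0$ lying in $Y_\reg$, with constant arc and with $g_0|_{t=0}=y_0\in Y'(k)$. Its field $\kappa_0$ is finite over $k(Y)$. Since $y_0\in Y'$, it has a conductor $D$ with $D(0)\ne0$. Put $d=\deg D$ and $c=\operatorname{ord}_\delta D(0)$. Choose $q$ such that $\kappa_0\,k(Y)^{1/q}$ is separable over $k(Y)^{1/q}$. Put $\vartheta=|\rho|^d$.

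\emph{Step 1: the flexible part.} Form a cluster $g'$ of $b$ copies of $g$, all with the same exponent $N_1$, using a chart of $X$ over $Y'$. Put
\[f_0(u)=\psi\big(g'(\rho u^q)\big).\]
The discs of the cluster become discs $\DD_i=\{|u-u_i|\le|\rho|^{1/q}\}$, with distinct $u_i\in k$. Outside the open discs, $f_0$ takes values in $\mathbb B$.

In the frame $\partial/\partial x$, choose a matrix of sections of $\cV$ along $g$ that reduces to $t^{-1}I$. By \eqref{eq:same}, after rescaling it gives a matrix $B_i$ of sections of $f_0^*T_Y$ on $\DD_i$. Fix $N_1$ so large that
\[\|B_i-(u-u_i)^{-q}I\|_{C_i}<\vartheta^4 .\]
Apply Lemma \ref{lem:spray} to $\psi\circ g_a$ over the ring $A[[a]]$, and specialize as in Proposition \ref{prop:cluster}(1). We obtain a constant $K>1$ and maps $s_i(\theta)\colon\DD_i\to Y_\reg$, analytic in $\theta\in\cO(\DD_i)^n$ for $\|\theta\|\le K^{-1}$. They send $C_i$ into $\mathbb B$, and there
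\begin{equation}\label{eq:spray}
x(s_i(\theta))=x(f_0)+B_i\theta+R_i(\theta),\qquad R_i(0)=0,\quad\|dR_i(\theta)\|\le K\|\theta\| .
\end{equation}
All of them come from a single power series, so $K$ is independent of $i$ and $b$.

\emph{Step 2: the cap.} Put $z=1/u$. Choose $\delta_0\in L^\times$ small, and then an integer $N$ large. Put $\varrho=|\rho|^{1/2q}$ and $\varrho_\infty=|\rho|^{1/N}$. Let $\DD_\infty=\{|z|\le\varrho_\infty\}$ and $\mathbb A=\{\varrho\le|z|\le\varrho_\infty\}$.

On $\mathbb A$, the map $f_0$ takes values in $\mathbb B$. So it defines a homomorphism from $k(Y)$ to the henselian local ring $\cO_L+\cO(\mathbb A)^{\circ\circ}$, whose residue field is algebraically closed. The image consists of $q$-th powers, so the homomorphism extends to $\kappa_0$. Extend it further to
\[\tau\colon\kappa_0[[\delta,t]]\to\cO(\mathbb A)^\circ,\qquad\delta\mapsto\delta_0,\quad t\mapsto z^N,\]
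and let $f_1=\tau g_0\colon\mathbb A\to Y_\reg$. For each generator $\varphi$ of the chart, $D(\varphi(g_0)-\varphi(\eta))$ is divisible by $\delta$, and $D(\varphi(g_0)-\varphi(y_0))$ is divisible by $t$. Hence
\begin{align*}
|\varphi(f_1)-\varphi(f_0)|&\le|\delta_0|\,\vartheta^{-1}&&\text{on }|z|=\varrho_\infty,\\
|\varphi(f_1)-\varphi(y_0)|&\le\varrho^N|\delta_0|^{-c}&&\text{on }|z|=\varrho .
\end{align*}
The dominant term of $\tau D$ is $z^{Nd}$ on the outer circle, and a constant of absolute value $|\delta_0|^c$ on the inner one. So $\tau D$ is a unit of absolute value $1$ times a monic polynomial $D^\sharp$ of degree $Nd$, whose roots lie between the two circles.

On the inner circle, split
\[(x(f_1)-x(y_0))/D^\sharp=\theta^++\theta^-\]
into non-negative and negative powers of $z$. Both parts have norm at most $\varrho^N|\delta_0|^{-2c}$. Let $\theta\in\cO(\DD_\infty)^n$ have norm less than $1$. By Lemma \ref{lem:hensel}, the function $x(f_1)+D^\sharp(\theta-\theta^-)$ lifts to a map $\mathbb A\to Y_\reg$. The function $x(y_0)+D^\sharp(\theta+\theta^+)$ lifts to a map from $\{|z|\le\varrho\}$ to the residue class of $y_0$. The two maps agree on the inner circle. They glue to a map $s_\infty(\theta)\colon\DD_\infty\to Y_\reg$, which sends $C_\infty$ into $\mathbb B$. There,
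\begin{equation}\label{eq:cap}
x(s_\infty(\theta))=x(f_0)+D^\sharp\theta+\mathrm{err},\qquad\|\mathrm{err}\|\le\max\big(|\delta_0|\vartheta^{-1},\ \varrho^N|\delta_0|^{-2c}\big).
\end{equation}
These bounds do not depend on $b$.

\emph{Step 3: gluing.} Choose $\delta_0$ and $N$ such that $\|\mathrm{err}\|<K^{-1}\vartheta^7$. Only then choose $b$, with $qb\ge Nd+1$. Take
\[\Delta_i=(u-u_i)^{-q}I,\qquad B_\infty=\Delta_\infty=D^\sharp I .\]
Lemma \ref{lem:cousin} gives a right inverse of norm at most $\vartheta^{-3}$. By \eqref{eq:spray}, \eqref{eq:cap} and the contraction principle, the equations
\[x(f_0)+v=x(s_i(\theta_i))\quad\text{on }C_i,\qquad i=1,\dots,b,\infty,\]
have a solution of norm less than $K^{-1}\vartheta^4$. The function $x(f_0)+v$ defines a map $\Omega\to\mathbb B$, which glues with the $s_i(\theta_i)$. By rigid GAGA, we obtain a morphism $f\colon\PP^1_L\to Y_\reg$.

The columns of $B_i+dR_i(\theta_i)$ are sections of $f^*T_Y$ on $\DD_i$, and those of $D^\sharp I$ are sections on $\DD_\infty$. Add one more disc, in a new residue class, with the matrix $(u-u_0)^2I$ and radius close to $1$. Since $Nd+2-qb\le1$, Lemma \ref{lem:cousin} still applies. So the \v Cech differential of $f^*T_Y(-2u_0)$ is surjective. Thus $H^1(\PP^1,f^*T_Y(-2))=0$, and $f^*T_Y$ is ample.
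\end{proof}

\begin{corollary}[Theorems (B) and (C)]\label{cor:main}
Any finite number of general points of $X$ lie on a rational curve contained in a given big open subset. Moreover, $X$ is separably rationally connected if and only if $H^0(X,\Omega^i_X)=0$ for $2\le i\le n-1$.
\end{corollary}
\begin{proof}
Compose the curve of Theorem \ref{thm:main} with a self-map of $\PP^1$ of large degree. Its general deformations pass through the required number of general points, and they avoid a given closed subset of codimension at least $2$ \cite[II.3]{Kol}. Their images under the finite morphism $Y\to X^{(e)}$ give the first assertion.

A smooth projective separably rationally connected variety has no nonzero forms of positive degree \cite[IV.3.8]{Kol}. Conversely, assume the stated vanishing. It also holds for $i=1$ and $i=n$, by \cite[Thms.~B, C]{KV}. The line bundle $\det Q_0$ is torsion, hence trivial. If $Q_0$ had rank $r>0$, its determinant would give a nonzero $r$-form. So $Q_0=0$ and $Y=X$, and Theorem \ref{thm:main} applies.
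\end{proof}

\begin{thebibliography}{OPTWX26}

\bibitem[Bha12]{Bha} B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. 148 (2012).

\bibitem[BK86]{BK} S.~Bloch and K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986).

\bibitem[BM16]{BM} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016.

\bibitem[Bos01]{Bos} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

\bibitem[dJO00]{dJO} A.~J.~de Jong and F.~Oort, \emph{Purity of the stratification by Newton polygons}, J. Amer. Math. Soc. 13 (2000).

\bibitem[Eke87]{Eke} T.~Ekedahl, \emph{Foliations and inseparable morphisms}, Proc. Sympos. Pure Math. 46, Part 2 (1987).

\bibitem[Elk73]{Elk} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup\'er. 6 (1973).

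\bibitem[Gei10]{Gei} T.~Geisser, \emph{Duality via cycle complexes}, Ann. of Math. 172 (2010).

\bibitem[GLP+15]{GLP} Y.~Gongyo, Z.~Li, Zs.~Patakfalvi, K.~Schwede, H.~Tanaka and R.~Zong, \emph{On rational connectedness of globally $F$-regular threefolds}, Adv. Math. 280 (2015).

\bibitem[JLR26]{JLR} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

\bibitem[Kol96]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KV23]{KV} J.~Krah and C.~Vial, \emph{On proper splinters in positive characteristic}, arXiv:2309.02511.

\bibitem[Lan04]{Lan} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[LL26]{LL} L.~Li and G.~Liu, \emph{Local fundamental group schemes of Frobenius-split varieties}, arXiv:2612.16072.

\bibitem[OPTWX26]{OPTWX} E.~A.~\"Ozavc\i, Zs.~Patakfalvi, K.~Tucker, J.~Waldron and Z.~Xu, \emph{On rational chain connectedness of globally $+$-regular varieties}, arXiv:2602.16945.

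\bibitem[Pol91]{Pol} E.~Poletsky, \emph{Plurisubharmonic functions as solutions of variational problems}, Proc. Sympos. Pure Math. 52, Part 1 (1991).

\bibitem[PZ21]{PZ} Zs.~Patakfalvi and M.~Zdanowicz, \emph{Ordinary varieties with trivial canonical bundle are not uniruled}, Math. Ann. 380 (2021).

\bibitem[She10]{She} M.~Shen, \emph{Foliations and rational connectedness in positive characteristic}, J. Algebraic Geom. 19 (2010).

\bibitem[Shi07]{Shi} A.~Shiho, \emph{On logarithmic Hodge--Witt cohomology of regular schemes}, J. Math. Sci. Univ. Tokyo 14 (2007).

\end{thebibliography}

\end{document}
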